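\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath,amsthm,amsfonts}

\newcommand{\R}{\mathbb{R}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Cy}{\mathcal{C}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\pf}{\noindent{\bf \textit{Proof:}} }
\newcommand{\pfof}[1]{\medskip\noindent{\bf \textit{Proof of #1:}} }

\theoremstyle{plain}
\newtheorem{defi}{Definition}[section]
\newtheorem{prop}[defi]{Proposition}
\newtheorem{teo}[defi]{Theorem}
\newtheorem{lema}[defi]{Lemma}
\newtheorem{remark}[defi]{Remark}

\numberwithin{equation}{section}

\begin{document}

\title[]{Partial Regularity and Singularities for Nonlocal Parabolic Problems with Dominating Gradient Terms.}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study Hamilton-Jacobi equations with a smooth, strictly convex Hamiltonian and a stable diffusion of order $\alpha \in (0,1)$. In this range the gradient term dominates at small scales and solutions develop singularities. We prove that every locally Lipschitz viscosity solution, however large, is smooth in space outside a closed set, each time slice of which has locally finite $(n-\alpha)$-dimensional Hausdorff measure. For superlinear coercive Hamiltonians the Lipschitz condition is automatic. We also identify the critical regularity: a solution which is better than $C^{1,1-\alpha}$ at a single point is smooth near that point, while a solution without shocks is always $C^{1,1-\alpha}$. This exponent is optimal, because every smooth nonconstant periodic datum has a multiple whose solution becomes singular without ever forming a shock. The results apply to the Dirichlet problem with loss of boundary conditions and to the fractal Burgers equation.
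\end{abstract}

\maketitle

\section{Introduction.}

The subject of this paper is the regularity of the solutions of
\begin{equation}\tag{E}\label{E}
\partial_t u - \I(u(\cdot,t),x) + H(x,t,Du) = 0 \quad \mbox{in} \ Q = \Omega \times (0,T),
\end{equation}
where $\Omega \subseteq \R^n$ is open, $0 < T \leq +\infty$, and the unknown $u$ is a bounded function on $\R^n \times (0,T)$. When $\Omega$ is bounded, one prescribes an initial datum and an exterior condition $u = \varphi$ in $\Omega^c \times (0,T)$. We call this Cauchy-Dirichlet problem (CP).

We fix $\alpha \in (0,1)$, and the nonlocal term is
\begin{equation*}
\I(\phi,x) = \int_{\R^n} [\phi(x+z) - \phi(x)] K^\alpha(z)dz, \qquad K^\alpha(z) = K(z)|z|^{-(n+\alpha)}.
\end{equation*}
Here $K$ is positive, smooth in $\R^n \setminus \{0\}$ and homogeneous of degree zero, but not necessarily even. A suitable constant $K$ gives $\I = -(-\Delta)^{\alpha/2}$.

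Since $\alpha < 1$, the gradient term is stronger than the diffusion at small scales. Barles and Topp~\cite{BT} showed that (CP) is well posed in the class of continuous functions in this regime, although the boundary condition may be lost. Our aim is to describe these solutions, that is, to find out how much regularization a dominated diffusion still provides.

The situation is well understood on both sides of the range $0<\alpha<1$. If $\alpha \geq 1$, the diffusion prevents singularities: see~\cite{Imbert, DI} for $\alpha > 1$ and~\cite{KNS, Silvestre1} for $\alpha = 1$. If there is no diffusion and $H$ is strictly convex, solutions are semiconcave and they form \textsl{shocks}, by which we mean points of nondifferentiability. Solutions without shocks are $C^{1,1}$, see~\cite{Fathi}. For smooth initial data the closure of the shock set is small~\cite{CMS}, but this property is inherited from the data. A semiconcave datum with a dense set of corners in one dimension produces shocks which are dense at all times.

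For $0 < \alpha < 1$, the regularity known for general solutions is that of first-order equations. There are Lipschitz estimates~\cite{BCCI, BKLT, BLT, CLLT} and semiconcavity estimates~\cite{CG}. Most of the finer results concern the \textsl{fractal Burgers equation}, which is satisfied by $\partial_x u$ when $n = 1$ and $H(p) = p^2/2$. Its solutions can blow up and form shocks~\cite{ADV, KNS, DDL}, and the first singularity of some special solutions is described in~\cite{CMP, OP}. Periodic solutions become smooth again after a long time~\cite{CCS, Kiselev}. It is also known that a drift of class $C^{\gamma}$ with $\gamma>1-\alpha$ does not destroy the regularizing effect~\cite{CW, Silvestre2}. These results do not describe a general solution after the first singularity. As far as we know, it was not known whether such a solution is smooth in any open set before the time of eventual regularity, nor whether blow-up always produces a shock.

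We answer both questions, for every $\alpha \in (0,1)$ and in every dimension. First, the solution is smooth outside a closed set $\Sigma$, and \textsl{at every time} the slice of $\Sigma$ has locally finite $\Ha^{n-\alpha}$ measure (Theorem~\ref{teopartial}). Thus a diffusion of arbitrarily small order rules out dense singularities at once. Second, the local behavior is governed by the exponent $2-\alpha$ (Theorem~\ref{teogap}). Flatness of this order with a small constant, at one point and one time, implies smoothness. Failure of such flatness with a large constant forces shocks nearby. Third, the intermediate behavior does occur: there are solutions with smooth data which become singular and then recover, while remaining $C^{1,1-\alpha}$ (Theorem~\ref{teocusp}).

Theorem~\ref{teopartial} is of the type proved by Caffarelli, Kohn and Nirenberg~\cite{CKN} for the Navier-Stokes equations. Its closest relatives are the theorem of Colombo and Haffter~\cite{CH} on the supercritical quasi-geostrophic equation, which relies on energy inequalities and needs $\alpha$ close to $1$, and the theorem of Armstrong, Silvestre and Smart~\cite{ASS} on uniformly elliptic equations. Our proof uses the two terms of~\eqref{E} in opposite directions of time. Regarding $\I(u)$ as a running cost, we show that flatness at scale $r$ propagates \textsl{backward} along a minimizing curve during a time $r^\alpha$. This is the time the diffusion needs to improve the flatness \textsl{forward}, at the initial point. The combination gives a decay estimate which involves a single time slice, and it seems to be new. The other tools are known. The variations of minimizing curves come from the first-order theory~\cite{CS, Fathi}, the improvement of flatness follows the scheme of Savin~\cite{Savin}, the supremum over larger scales is borrowed from Serra~\cite{Serra}, and Duhamel's formula along a flow is used for linear equations in~\cite{CdRMP}.

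We do not know whether the dimension $n-\alpha$ is optimal. Planar shocks show that it cannot be lowered below $n-1$. Nonconvex or degenerate Hamiltonians are not treated here.

\medskip
\noindent
{\bf Organization of the Paper:} Section~\ref{notationsection} fixes the notation and Section~\ref{assumptionsection} contains the assumptions and the statements. Section~\ref{firstordersection} collects the estimates which come from the gradient term. The regularity criterion is proved in Section~\ref{regularitysection}, and Theorems~\ref{teopartial} and~\ref{teogap} in Section~\ref{proofsection}. Section~\ref{stabilitysection} deals with stability and large time behavior, and ends with the proof of Theorem~\ref{teocusp}.


\section{Basic Notation and Notion of Solution.}
\label{notationsection}

We write $B_r(x)$ for open balls, $B_r = B_r(0)$ and $\Cy_R = B_R \times (-R,R)$. The gradient $D$, the superdifferential $D^+$ and all finite differences act on the space variable only. We set
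$$
\delta_h^2 \phi(x) = \phi(x+h) + \phi(x-h) - 2\phi(x), \qquad \Delta_h^k = (\delta_h^2)^{k/2} \quad \mbox{for even } k.
$$
For noninteger $\nu>0$, $C^\nu$ is the H\"older space $C^{\lfloor \nu \rfloor, \nu - \lfloor \nu \rfloor}$. Recall that a bounded continuous function with $|\Delta_h^k \phi| \leq C|h|^\nu$ in an open set, where $\nu < k$, is locally $C^\nu$ there. We measure the flatness of $u$ by
\begin{equation*}
\omega(x,t;\rho) = \sup_{|h| \leq \rho} |\delta_h^2 u(x,t)|, \qquad
\Theta(x,t) = \limsup_{\rho \to 0} \frac{\omega(x,t;\rho)}{\rho^{2-\alpha}}.
\end{equation*}
The exponent is dictated by the scaling $u \mapsto r^{\alpha-2}u(rx, r^\alpha t)$, which preserves~\eqref{E} when $H$ is a quadratic form.

Fix a smooth function $0 \leq \chi \leq 1$, equal to $1$ in $B_1$ and supported in $B_2$. For $\rho > 0$ we split $K^\alpha(z) = \chi(z/\rho)K^\alpha(z) + K_\rho(z)$, and we call the corresponding parts of $\I$ the \textsl{near} and \textsl{far parts at scale $\rho$}. We have $|D^j K_\rho(z)| \leq C_j(\rho + |z|)^{-n-\alpha-j}$. The function $\delta_h^2 K_\rho$ is an average of translates of $(h \cdot D)^2K_\rho$, so it is orthogonal to affine functions. Hence, if $\phi$ is bounded, $\pi$ is affine and $|h| \leq \rho$,
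\begin{equation}\label{far}
\Big| \int \delta_h^2\phi \, K_\rho \, dz \Big| = \Big| \int (\phi - \pi) \, \delta_h^2 K_\rho \, dz \Big| \leq C|h|^2 \int \frac{|\phi(z) - \pi(z)|}{(\rho + |z|)^{n+\alpha+2}}dz.
\end{equation}

The semigroup generated by $\I$ has the form $e^{\sigma \I}\phi(x) = \int G_\sigma(y-x)\phi(y)dy$, where $G_\sigma$ is a smooth probability density and
\begin{equation}\label{heat}
|D^k G_\sigma(y)| \leq C_k \, \sigma \, (\sigma^{1/\alpha} + |y|)^{-n-\alpha-k}, \qquad k \geq 0.
\end{equation}
Indeed, the symbol $\Psi$ of $-\I$ is smooth away from the origin and homogeneous of degree $\alpha$, with $\mathrm{Re}\,\Psi \geq c|\xi|^\alpha$. So each function $\xi_{i_1} \cdots \xi_{i_k}e^{-\Psi(\xi)}$ decays rapidly, and near the origin it is a polynomial plus a symbol of order $k + \alpha$. A dyadic decomposition gives~\eqref{heat} for $\sigma = 1$, and the general case follows by scaling.

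\begin{defi}\label{defsol}
Let $u$ be a bounded Borel function on $\R^n \times (0,T)$, continuous in $Q$, such that $t \mapsto u(\cdot,t)$ is continuous in $L^1_{loc}(\R^n)$. We say that $u$ is a solution of~\eqref{E} if the following holds. Whenever $\phi$ is smooth and $u - \phi$ has a local maximum (resp. minimum) at $(x,t) \in Q$, the integral $\I(u(\cdot,t),x)$ converges absolutely and
$$
\partial_t \phi(x,t) - \I(u(\cdot,t),x) + H(x,t,D\phi(x,t)) \leq 0 \quad (\mbox{resp.} \geq 0).
$$
We call $u$ a Lipschitz solution if moreover $Du \in L^\infty_{loc}(Q)$.
\end{defi}

This is the usual notion of viscosity solution~\cite{BI, BT}. There one replaces $u$ by $\phi$ in the integral over $B_\delta$, and letting $\delta \to 0$ gives the form above because $\alpha < 1$. The solutions of (CP) constructed in~\cite{BT}, extended by $\varphi$, satisfy Definition~\ref{defsol} whether or not they attain the boundary data.

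\begin{defi}
A point of $Q$ is regular if, in a neighborhood of it, $D^k u$ exists and is continuous for every $k$. The other points form the singular set $\Sigma$, which is closed in $Q$. A shock is a point $(x,t) \in Q$ such that $u(\cdot,t)$ is not differentiable at $x$.
\end{defi}

Near a regular point $\partial_t u$ is continuous too, and~\eqref{E} holds classically.


\section{Assumptions and Main Results.}
\label{assumptionsection}

\subsection{Hamiltonian and Examples.}
Our standing assumption is

\medskip
\noindent
(A) \textsl{$H \in C^\infty(Q \times \R^n)$ and the matrix $D^2_{pp}H$ is positive definite at every point.}

\medskip

No growth condition is needed for Lipschitz solutions. To cover all solutions we use the following differential form of the superlinear coercivity of~\cite{BT}.

\medskip
\noindent
(B) \textsl{There is $m > 1$ such that, for $(x,t)$ in any compact subset of $Q$, there are $c, C > 0$ with}
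\begin{equation*}
p \cdot D_pH - H \geq c|p|^m - C, \qquad |D_xH| + (1 + |p|)|D_pH| \leq C(1 + |p|)^m.
\end{equation*}

For instance, let $a > 0$, $b$ and $f$ be smooth, and
$$
H(x,t,p) = a(x,t)(1 + |p|^2)^{m/2} + b(x,t) \cdot p - f(x,t).
$$
If $m > 1$, then (A) and (B) hold. If $m = 1$, then $H$ is a Bellman Hamiltonian with bounded drifts, and (A) holds.

\begin{remark}\label{rmkdiscount}
If $u$ solves~\eqref{E} with an additional discount term $\lambda_0 u$, $\lambda_0 \in \R$, then $e^{\lambda_0 t}u$ solves~\eqref{E} on bounded time intervals, with the Hamiltonian $e^{\lambda_0 t}H(x,t,e^{-\lambda_0 t}p)$. So Theorems~\ref{teopartial} and~\ref{teogap} also apply to discounted equations and to stationary ones.
\end{remark}

\subsection{Main Results.}

\begin{teo}\label{teopartial}{\bf (Partial Regularity)}
Let $\alpha \in (0,1)$ and assume (A). Let $u$ be a Lipschitz solution of~\eqref{E}, or any solution if (B) holds. Then, for every compact set $\mathcal{K} \subset Q$,
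\begin{equation*}
\sup_{0 < t < T} \ \Ha^{n-\alpha}\big(\{x : (x,t) \in \Sigma \cap \mathcal{K}\}\big) < +\infty.
\end{equation*}
Moreover, each of these slices has upper Minkowski dimension at most $n - \alpha$, and $\Sigma \cap \mathcal{K}$ has upper Minkowski dimension at most $n + 1 - \alpha$. In particular, $u$ is a classical solution in an open subset of $Q$ of full measure.
\end{teo}

\begin{teo}\label{teogap}{\bf (Critical Regularity)}
Under the assumptions of Theorem~\ref{teopartial}, for every compact set $\mathcal{K} \subset Q$ there are constants $0 < \epsilon_0 \leq M_0$ such that the following holds for $(x,t) \in \mathcal{K}$.

\noindent
{\bf (i)} If $\Theta(x,t) < \epsilon_0$, then $(x,t)$ is a regular point.

\noindent
{\bf (ii)} If $(x,t)$ is not in the closure of the set of shocks, then $\Theta(x,t) \leq M_0$. Moreover, near $(x,t)$ the function $u$ is $C^1$, and it is $C^{1,1-\alpha}$ in space, uniformly in time.
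\end{teo}

Thus there are at most three kinds of points: regular points, limits of shocks, and points near which $u$ is $C^1$ but where $Du$ has a cusp of order exactly $1-\alpha$. The third kind has no analogue for first-order equations. The next theorem shows that it occurs, so that the exponent $2-\alpha$ cannot be improved in either part of Theorem~\ref{teogap}.

\begin{teo}\label{teocusp}{\bf (Singularities without Shocks)}
Let $\alpha \in (0,1)$, $Q = \R^n \times (0,+\infty)$ and $H(p) = |p|^2/2$. Let $u_0$ be smooth, $\mathbb{Z}^n$-periodic and nonconstant. For $\lambda \geq 0$, let $u_\lambda$ be the solution of~\eqref{E} with initial datum $\lambda u_0$. Then there is $\lambda^* \in (0,+\infty)$ such that:

\noindent
{\bf (i)} For $\lambda < \lambda^*$, $u_\lambda$ has no singular point.

\noindent
{\bf (ii)} $u_{\lambda^*}$ belongs to $C^1(Q)$, and $Du_{\lambda^*}(\cdot,t)$ is bounded in $C^{1-\alpha}(\R^n)$ uniformly in $t$.

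\noindent
{\bf (iii)} The singular set of $u_{\lambda^*}$ is nonempty and contained in a slab $\R^n \times [t_1,t_2]$ with $0 < t_1 \leq t_2 < +\infty$. At each of its points, $0 < \Theta < +\infty$.
\end{teo}

For $n = 1$ these theorems apply to the periodic entropy solutions $v = \partial_x u$, with zero mean, of the fractal Burgers equation $\partial_t v + v\partial_x v + (-\Delta)^{\alpha/2}v = 0$. At each positive time, $v$ is smooth outside a closed set of dimension at most $1-\alpha$. Continuous entropy solutions are $C^{1-\alpha}$, and their gradient may blow up.


\section{Estimates Coming from the Gradient Term.}
\label{firstordersection}

The results of this section are local versions of familiar estimates. They do not use the positivity of $K$, only its nonnegativity.

\subsection{Lipschitz Regularity.}
We use the weak Bernstein method, see~\cite{Barles, BLT}.

\begin{prop}\label{propLip}
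If (B) holds, every solution of~\eqref{E} is a Lipschitz solution. The local bounds for $Du$ depend on $u$ only through $\|u\|_\infty$.
\end{prop}

\pf Translations, dilations and increasing affine changes of $u$ preserve the form of~\eqref{E} and (B). So we assume that $0 \leq u \leq 1$ and $\bar{\Cy}_2 \subset Q$. For $|x|^2 + t^2 < 1$ and $y \in \bar{B}_2$, let
$$
d = 1 - |x|^2 - t^2, \qquad \psi(x,t) = M/d, \qquad \eta(x,y,t) = \psi(x,t)|x-y|.
$$
We claim that $(1-\eta)u(x,t) - u(y,t) - \eta \leq 0$ if $M \geq 1$ is large. This gives $u(x,t) - u(y,t) \leq 2\psi|x-y|$, which is the result.

Suppose not. Then the supremum of
$$
(1-\eta)u(x,t) - u(y,s) - \eta - \varepsilon^{-1}(t-s)^2, \qquad (y,s) \in \bar{\Cy}_2,
$$
is bounded below by a positive constant independent of $\varepsilon$. Where this function is positive, $\eta < 1/2$ and $|t-s| \leq \varepsilon^{1/2}$. By the uniform continuity of $u$, along maximizing sequences $|x-y|$ stays above a positive constant independent of small $\varepsilon$, and so does $d \geq 2M|x-y|$. Hence the supremum is attained at an interior point $(x,t,y,s)$. Below, all quantities are evaluated there, and $o(1)$ refers to $\varepsilon \to 0$.

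Set $\mu = 1-\eta$, $P = (1 + u(x,t))D_x\eta$ and $P' = -(1 + u(x,t))D_y\eta$. The viscosity inequalities at $(x,t)$ and $(y,s)$ give
\begin{equation}\label{Bern}
\mu H(x,t,P/\mu) - H(y,s,P') \leq 2|\partial_t \eta| + \mu\I(u(\cdot,t),x) - \I(u(\cdot,s),y).
\end{equation}
We have $|P - P'| + |\partial_t\eta| \leq C\eta/d = C\eta\psi/M$ and $\psi \leq |P'| \leq 2\psi$. So $|P|$ is comparable to $\psi$ when $M$ is large. The first inequality in (B) gives $\mu H(x,t,P/\mu) - H(x,t,P) \geq \eta(c|P|^m - C)$. With the second one, the left-hand side of~\eqref{Bern} is at least $(c' - C/M)\eta\psi^m - o(1)$, where $c'>0$.

We split the nonlocal terms at scale $d/8$. For $|z| \leq d/4$, comparing the maximum with the value at $(x+z,t,y+z,s)$ gives
$$
\mu\big(u(x+z,t) - u(x,t)\big) - \big(u(y+z,s) - u(y,s)\big) \leq C\eta|z|/d.
$$
So the near parts contribute at most $C\eta d^{-\alpha}$. Since $\mu u(x,t) > u(y,s)$ and $\mu u \leq u$, the far parts contribute at most
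$$
\int [u(x+z,t) - u(y+z,s)]K_{d/8}(z)dz \leq |x-y|\,\|DK_{d/8}\|_{L^1} + o(1) \leq C\eta d^{-\alpha} + o(1).
$$
Since $d^{-\alpha} \leq \psi/M$, \eqref{Bern} yields $(c' - C/M)\eta\psi^m \leq o(1)$. But $\eta\psi^m \geq |x-y|$ is bounded away from zero, which is a contradiction for $M$ large.
\qed

\subsection{Characteristics.}\label{subsecchar}
From now until the end of Section~\ref{proofsection}, (A) holds and $u$ is a Lipschitz solution. Our statements are local. After a translation and a change of variables $(x,t) \mapsto (Rx, R^\alpha t)$, which multiplies $\Theta$ by a constant, we assume
\begin{equation*}
\bar{\Cy}_7 \subset Q, \qquad |Du| \leq \ell \quad \mbox{in} \ \Cy_7.
\end{equation*}
By \textsl{the data} we mean $n$, $\alpha$, $K$, $\ell$, $\|u\|_\infty$ and the restriction of $H$ to $\bar{\Cy}_7 \times \R^n$. Constants $C$ depend only on the data and on the exponents in use.

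For $(x,t) \in \Cy_6$ we have $|u(x+z,t) - u(x,t)| \leq C|z|$ for all $z \in \R^n$. Hence
$$
g(x,t) := \I(u(\cdot,t),x)
$$
is bounded and continuous in $\Cy_6$. In this cylinder $u$ is a viscosity solution of the first-order equation
\begin{equation}\label{firstorder}
\partial_t u + H(x,t,Du) = g(x,t).
\end{equation}
In particular $u$ is Lipschitz in $(x,t)$, and~\eqref{firstorder} holds almost everywhere. Adding to $H$ a smooth convex function of $p$ which vanishes in $B_{\ell+1}$, we may assume that $H$ is superlinear in $p$. Then $L(x,t,v) = \sup_p \{p \cdot v - H(x,t,p)\}$ is smooth. Let $A \geq 1$ be a bound for $|D_pH|$ on $\bar{\Cy}_7 \times \bar{B}_\ell$, and $\tau_0 = 1/(2A)$.

We recall two classical consequences of~\eqref{firstorder}, see~\cite{BCD, CS}. First, each Lipschitz curve $\gamma$ on $[s,t]$ with graph in $\Cy_6$ satisfies
\begin{equation}\label{DPP}
u(\gamma(t),t) - u(\gamma(s),s) \leq \int_s^t [L(\gamma,\sigma,\dot\gamma) + g(\gamma,\sigma)]d\sigma.
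\end{equation}
This follows by mollifying the inequalities $\partial_t u + v \cdot Du \leq L + g$. We call $\gamma$ a \textsl{characteristic} if $|\dot\gamma| \leq A$ and equality holds in~\eqref{DPP}. Equality then holds on all subintervals. Second, for each $(x,t) \in \Cy_5$ there is a characteristic on $[t-\tau_0,t]$ with $\gamma(t) = x$. We call it a \textsl{backward characteristic from $(x,t)$}. Its existence follows from the local Lax-Oleinik formula. Indeed, $H = \max_{|v| \leq A}\{p \cdot v - L\}$ for $|p| \leq \ell$, so by comparison in cones $u$ is the value function of the control problem with velocities $|v| \leq A$ and running cost $L + g$, and this problem has minimizers.

Let $\gamma$ be a characteristic on $[s,t]$. Let $h(\cdot)$ be Lipschitz, with $|\dot h| \leq 2\ell + 1$ and with the graphs of $\gamma \pm h$ in $\Cy_6$. We add~\eqref{DPP} for $\gamma + h$ and $\gamma - h$, and subtract twice the equality for $\gamma$. This gives
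\begin{equation}\label{secondvar}
\begin{split}
& \delta^2_{h(t)}u(\gamma(t),t) - \delta^2_{h(s)}u(\gamma(s),s) \\
& \qquad \leq \int_s^t \big[C_L(|h|^2 + |\dot h|^2) + \delta^2_{h(\sigma)}g(\gamma(\sigma),\sigma)\big]d\sigma,
\end{split}
\end{equation}
where $C_L \geq 1$ depends only on the data. Note that $\delta_h^2 g = \I(\delta_h^2 u)$.

\subsection{Semiconcavity.}

\begin{prop}\label{propsc}
There is $C_0$, depending only on the data, such that $u(\cdot,t) - \frac{C_0}{2}|x|^2$ is concave in $B_4$ for all $|t| < 4$.
\end{prop}

\pf Let $d(x,t) = \min\{5 - |x|, 5 - |t|\}$ and $\psi = M/d$, with $M \geq 64\ell + 1$. It suffices to show that, for $M$ large,
$$
\delta_h^2 u(x,t) - \psi(x,t)|h|^2 \leq 0 \quad \mbox{for} \ (x,t) \in \Cy_5, \ |h| \leq d(x,t)/8.
$$
Suppose that the supremum of the left-hand side is positive. Since $|\delta_h^2 u| \leq 2\ell|h|$, along a maximizing sequence $|h|$ is bounded away from zero and $\psi|h| \leq 2\ell$, so that $|h| \leq d/32$. Hence there is an interior maximum point $(x,t,h)$, with $h \neq 0$.

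Take a backward characteristic $\gamma$ from $(x,t)$, and let $h(\sigma) = (1 - k(t-\sigma))h$ with $k = \psi(x,t)/C_L$. Then $|\dot h| \leq 2\ell$. By maximality, for $s$ close to $t$ the left-hand side of~\eqref{secondvar} is at least $\psi(x,t)|h|^2 - \psi(\gamma(s),s)|h(s)|^2$. Dividing by $(t-s)|h|^2$ and letting $s \uparrow t$, we get
\begin{equation}\label{sc1}
2k\psi - AMd^{-2} \leq C_L(1 + k^2) + |h|^{-2}\I(\delta_h^2u(\cdot,t),x).
\end{equation}
We split $\I$ at scale $d/4$. For $|z| \leq d/2$, maximality gives
$$
\delta_h^2u(x+z,t) - \delta_h^2u(x,t) \leq CMd^{-2}|h|^2|z|,
$$
so the near part is at most $CMd^{-1-\alpha}|h|^2$. In the far part we drop the term $-\delta_h^2u(x,t) \leq 0$ and use~\eqref{far} with the constant $\pi = u(x,t)$. This gives the bound $Cd^{-1-\alpha}|h|^2$. Since $d \leq 5$, \eqref{sc1} becomes $M^2d^{-2} \leq CMd^{-2}$, which is false for $M$ large.
\qed

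\begin{lema}\label{lemamomentum}
Let $\gamma$ be a characteristic with graph in $\Cy_4$. For almost every $s$ there is $p(s) \in D^+u(\gamma(s),s)$ such that $\dot\gamma(s) = D_pH(\gamma(s),s,p(s))$.
\end{lema}

\pf Let $s$ be a Lebesgue point of $\dot\gamma$, and $p(s) = D_vL(\gamma(s),s,\dot\gamma(s))$. Given $w \in \R^n$, apply~\eqref{DPP} to $\gamma(\sigma) + (\sigma - s + \varepsilon)w$ on $[s-\varepsilon,s]$ and subtract the equality for $\gamma$. Letting $\varepsilon \to 0$, the directional derivative of $u(\cdot,s)$ at $\gamma(s)$ satisfies
$$
\partial_w u \leq L(\gamma(s),s,\dot\gamma(s) + w) - L(\gamma(s),s,\dot\gamma(s)).
$$
By homogeneity, $\partial_w u \leq p(s) \cdot w$ for all $w$. For a semiconcave function this means that $p(s) \in D^+u$. The formula for $\dot\gamma$ is Legendre duality.
\qed


\section{The Regularity Criterion.}
\label{regularitysection}

We fix an exponent $\beta$ and set
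$$
\max\{2-\alpha, 3/2\} < \beta < 2, \qquad \kappa = \beta - 2 + \alpha > 0, \qquad r_0 = \min\{1/4, \tau_0^{1/\alpha}\}.
$$
For $(x,t) \in \Cy_3$ and $0 < r \leq r_0$ we define
\begin{equation*}
N(x,t;r) = 1 + \sup_{r \leq \rho \leq 1} \rho^{-\beta}\omega(x,t;\rho), \qquad E(x,t;r) = r^\kappa N(x,t;r).
\end{equation*}
Both are continuous in $(x,t)$, and $N$ is nonincreasing in $r$. The \textsl{excess} $E$ is the critical quantity: since
$$
E(x,t;r) = r^\kappa + \sup_{r \leq \rho \leq 1}(r/\rho)^\kappa \rho^{\alpha-2}\omega(x,t;\rho),
$$
we have
\begin{equation}\label{ETheta}
r^{\alpha-2}\omega(x,t;r) \leq E(x,t;r), \qquad \limsup_{r \to 0}E(x,t;r) \leq \Theta(x,t).
\end{equation}

\subsection{Backward Propagation of Flatness.}
By semiconcavity, second differences centered at a single point control $u$ and $Du$ around that point.

\begin{lema}\label{lemaflat}
Let $(x,t) \in \Cy_3$, $r \leq r_0$, $p \in D^+u(x,t)$ and $N = N(x,t;r)$. Then:

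\noindent
{\bf (i)} $|u(x+y,t) - u(x,t) - p \cdot y| \leq CN(r + |y|)^\beta$ for all $y \in \R^n$.

\noindent
{\bf (ii)} $|Du(x+y,t) - p| \leq CN(r + |y|)^{\beta-1}$ for almost every $y \in B_1$.

\noindent
{\bf (iii)} $|\delta_h^2g(x,t)| \leq CN\rho^{\beta-\alpha}$ if $|h| \leq \rho$ and $r \leq \rho \leq 1/4$.
\end{lema}

\pf Let $w(y) = u(x+y,t) - u(x,t) - p \cdot y$. For $|y| \leq 1$ we have $w(y) \leq \frac{C_0}{2}|y|^2$, and therefore
$$
w(y) = \delta_y^2u(x,t) - w(-y) \geq -\omega(x,t;|y|) - \tfrac{C_0}{2}|y|^2.
$$
For $|y| \geq 1$ we have $|w(y)| \leq C|y|$. This proves (i).

The function $w - \frac{C_0}{2}|y|^2$ is concave in $B_1$. So, for $\rho \leq 1/2$, its gradient in $B_\rho$ is bounded by $2/\rho$ times the supremum of its absolute value in $B_{2\rho}$. This proves (ii) for $|y| \leq 1/2$. For $|y| \geq 1/2$, (ii) follows from $|Du| \leq \ell$.

For (iii) we split $\I(\delta_h^2u)$ at scale $\rho$. By (ii), $|\delta_h^2w(z) - \delta_h^2w(0)| \leq CN\rho^{\beta-1}|z|$ for $|z| \leq 2\rho$, so the near part is bounded by $CN\rho^{\beta-\alpha}$. By~\eqref{far} and (i), the far part is bounded by
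$$
C\rho^{-\alpha}|\delta_h^2u(x,t)| + CN\rho^2\int(\rho + |z|)^{\beta-n-\alpha-2}dz \leq CN\rho^{\beta-\alpha}.
$$
\qed

\begin{lema}\label{lemaback}
Let $(x,t) \in \Cy_2$, $r \leq r_0$, and let $\gamma$ be a backward characteristic from $(x,t)$. Then
$$
N(\gamma(s),s;r) \leq CN(x,t;r) \quad \mbox{for all} \ s \in [t - r^\alpha, t].
$$
\end{lema}

\pf The graph of $\gamma$ lies in $\Cy_3$. Write $N(s) = N(\gamma(s),s;r)$, and let $r \leq \rho \leq 1/4$ and $|h| \leq \rho$. By~\eqref{secondvar} with constant $h$ and Lemma~\ref{lemaflat} (iii),
$$
-\delta_h^2u(\gamma(s),s) \leq \omega(x,t;\rho) + C\rho^2 + C\rho^{\beta-\alpha}\int_s^tN(\sigma)d\sigma.
$$
Also $\delta_h^2u(\gamma(s),s) \leq C_0\rho^2$, while $\omega \leq C$ takes care of $\rho \geq 1/4$. We divide by $\rho^\beta$ and take the supremum, to obtain
$$
N(s) \leq N(t) + C + Cr^{-\alpha}\int_s^tN(\sigma)d\sigma.
$$
Since $N(t) \geq 1$, Gronwall's inequality gives the result.
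\qed

\subsection{Improvement of Flatness.}
The diffusion enters through the following estimate, which tolerates the growth of order $\beta > \alpha$ in Lemma~\ref{lemaflat}.

\begin{lema}\label{lemakernel}
Let $k \geq 2$ be even, $0 \leq a \leq k$ and $r \geq 0$. Let $\phi$ be bounded, and assume that $|\phi(y) - \pi(y)| \leq B(r + |y|)^a$ a.e. in $\R^n$, for a polynomial $\pi$ of degree less than $k$. Then, with $\varrho = |h| + \sigma^{1/\alpha}$,
$$
|\Delta_h^k(e^{\sigma\I}\phi)(0)| \leq CB(|h|/\varrho)^k(r + \varrho)^a.
$$
\end{lema}

\pf The function $\Delta_h^kG_\sigma$ is an average of translates of $(h \cdot D)^kG_\sigma$ by vectors of length at most $k|h|/2$. By~\eqref{heat} it is orthogonal to $\pi$, so we have to estimate $\int(\phi - \pi)\Delta_h^kG_\sigma$. For the region $|y| \leq k\varrho$ we use
$$
\|\Delta_h^kG_\sigma\|_{L^1} \leq C\min\{1, |h|^k\sigma^{-k/\alpha}\} \leq C(|h|/\varrho)^k.
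$$
For $|y| \geq k\varrho$ we use $|\Delta_h^kG_\sigma(y)| \leq C|h|^k\varrho^\alpha|y|^{-n-\alpha-k}$ and $a < k + \alpha$.
\qed

\medskip

We now write Duhamel's formula in the frame of a characteristic. Fix a smooth function $\zeta$, equal to $1$ in $B_5$ and with compact support in $B_6$. The function $U = \zeta u$ is bounded and Lipschitz in $\R^n \times (-5,5)$, and
$$
\partial_tU - \I(U) = f - H(x,t,Du) \quad \mbox{a.e. in} \ \Cy_4, \qquad \mbox{where} \ f = \I((1-\zeta)u).
$$
All the space derivatives of $f$ are bounded in $\Cy_4$, because $K$ is smooth. Let $\gamma$ be a backward characteristic from $(x,t) \in \Cy_2$, and let
$$
V(y,s) = U(\gamma(s) + y,s), \qquad F = \partial_sV - \I(V).
$$
Then $F$ is bounded. By mollification, for $0 < \tau \leq \tau_0$ and small $h$ (with $k|h| \leq 2$),
\begin{equation}\label{Duhamel}
\Delta_h^ku(x,t) = \Delta_h^k\big(e^{\tau\I}V(\cdot,t-\tau)\big)(0) + \int_0^\tau\Delta_h^k\big(e^{\sigma\I}F(\cdot,t-\sigma)\big)(0)d\sigma.
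\end{equation}
For almost every $(y,s)$ with $|y| < 1$ we have $F(y,s) = \Phi_s(y,Du(\gamma(s)+y,s))$, where
$$
\Phi_s(y,q) = f(\gamma(s)+y,s) + \dot\gamma(s) \cdot q - H(\gamma(s)+y,s,q).
$$
The derivatives of $\Phi_s$ are bounded on $B_1 \times \bar{B}_{\ell+1}$, uniformly in $s$. Lemma~\ref{lemamomentum} gives the cancellation
\begin{equation}\label{cancel}
D_q\Phi_s(0,p(s)) = 0.
\end{equation}

\begin{lema}\label{lemaimprove}
There is $C_1$ such that, for $(x,t) \in \Cy_2$, $r \leq r_0$ and $0 < \vartheta \leq 1$,
$$
\omega(x,t;\vartheta r) \leq C_1\big(\vartheta^2 + E(x,t;r)\big)\,r^\beta N(x,t;r).
$$
\end{lema}

\pf Let $N = N(x,t;r)$ and $|h| \leq \vartheta r$. We use~\eqref{Duhamel} with $k = 2$ and $\tau = r^\alpha$. By Lemma~\ref{lemaback} and Lemma~\ref{lemaflat} (i), $V(\cdot,t-\tau)$ differs from an affine function by at most $CN(r + |y|)^\beta$. By Lemma~\ref{lemakernel}, the first term in~\eqref{Duhamel} is bounded by $CN\vartheta^2r^\beta$.

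Next, for almost every $s \in [t-\tau,t]$, let $\pi_s(y) = \Phi_s(0,p(s)) + D_y\Phi_s(0,p(s)) \cdot y$. By~\eqref{cancel}, Lemma~\ref{lemaback} and Lemma~\ref{lemaflat} (ii), for $|y| < 1$,
$$
|F(y,s) - \pi_s(y)| \leq C\big(|y|^2 + |Du(\gamma(s)+y,s) - p(s)|^2\big) \leq CN^2(r + |y|)^{2\beta-2}.
$$
The final bound also holds for $|y| \geq 1$, because $F$ is bounded and $2\beta - 2 \geq 1$. By Lemma~\ref{lemakernel}, the second term in~\eqref{Duhamel} is bounded by
$$
CN^2r^{2\beta-2+\alpha} = CE(x,t;r)\,r^\beta N.
$$
\qed

\begin{prop}\label{propeps}{\bf (Regularity Criterion)}
There is $\epsilon > 0$, depending only on the data and $\beta$, with the following property. Let $O \subset \Cy_2$ be open and $r \leq r_0$. If $E(\cdot,\cdot;r) \leq \epsilon$ in $O$, then all the points of $O$ are regular. On each compact subset of $O$, $D^ku$ is bounded in terms of the data, $\beta$, $k$, $r$ and the distance to $\partial O$.

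In particular, by continuity, a point $(x,t) \in \Cy_2$ is regular if $E(x,t;r) < \epsilon$ for a single $r \leq r_0$.
\end{prop}

\pf \textsl{Step 1: $C^\beta$ regularity.} Choose $\vartheta \in (0,1)$ with $C_1\vartheta^{2-\beta} \leq 1/4$, and then $\epsilon_1 > 0$ with $C_1\epsilon_1\vartheta^{-\beta} \leq 1/4$. Fix $(x,t) \in O$ and omit it from the notation. By Lemma~\ref{lemaimprove},
\begin{equation}\label{step}
E(r') \leq \epsilon_1 \quad \Longrightarrow \quad (\vartheta r')^{-\beta}\omega(\vartheta r') \leq N(r')/2.
\end{equation}
Let $\epsilon = \vartheta^\beta\epsilon_1/2$ and $N_* = 2\vartheta^{-\beta}N(r)$, so that $N_*\geq 2$ and $r^\kappa N_* \leq \epsilon_1$. We show that $N(\vartheta^jr) \leq N_*$ for all $j \geq 1$. For $j = 1$ this follows from the monotonicity of $\omega$. Assume it for some $j$, and let $r' \in [\vartheta^jr,r]$. Then $N(r') \leq N_*$ and $E(r') \leq \epsilon_1$. So~\eqref{step} gives $\rho^{-\beta}\omega(\rho) \leq N_*/2$ for $\rho \in [\vartheta^{j+1}r,\vartheta r]$, and the claim follows for $j+1$.

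Thus $\omega(x,t;\rho) \leq \epsilon_1r^{-\kappa}\rho^\beta$ for all $(x,t) \in O$ and $\rho \leq 1$. Hence $u$ is $C^\beta$ in space, locally uniformly in $O$.

\textsl{Step 2: higher regularity.} Assume that $u$ is $C^\nu$ in space, locally uniformly in $O$, for some noninteger $\nu \geq \beta$. Let $(x,t)$ range over a compact subset of $O$. Choose $\tau > 0$ so small that the tubes $\{(\gamma(s) + y,s) : |y| \leq \tau, \ t - \tau \leq s \leq t\}$ around the backward characteristics stay in another compact subset of $O$.

Let $\Pi_s$ be the Taylor polynomial of degree $\lfloor\nu\rfloor - 1$ of $y \mapsto Du(\gamma(s)+y,s)$ at $y = 0$. For small $|y|$,
$$
|Du - \Pi_s(y)| \leq C|y|^{\nu-1}, \qquad |Du - p(s)| + |\Pi_s(y) - p(s)| \leq C|y|^{\min\{1,\nu-1\}}.
$$
By~\eqref{cancel} and the mean value theorem,
$$
|F(y,s) - \Phi_s(y,\Pi_s(y))| \leq C|y|^a, \qquad a = \nu - 1 + \min\{1,\nu-1\}.
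$$
The function $y \mapsto \Phi_s(y,\Pi_s(y))$ is smooth near the origin, uniformly in $s$. So $F(\cdot,s)$ differs from a polynomial of degree at most $a$ by $C|y|^a$. As $F$ is bounded, this holds for all $y \in \R^n$. Take an even integer $k > a + 1$. Then~\eqref{Duhamel}, \eqref{heat} and Lemma~\ref{lemakernel} with $r = 0$ give
$$
|\Delta_h^ku(x,t)| \leq C|h|^k + C|h|^k\int_0^\infty(|h| + \sigma^{1/\alpha})^{a-k}d\sigma \leq C|h|^{a+\alpha}.
$$
Since $a + \alpha = \nu + \min\{\alpha,\nu - 2 + \alpha\} \geq \nu + \kappa$, each step gains at least $\kappa/2$ derivatives, locally uniformly in the same set $O$. So all the space derivatives of $u$ are locally bounded in $O$. They are continuous in $(x,t)$ by interpolation, because $u$ is continuous.
\qed


\section{Proof of the Regularity Theorems.}
\label{proofsection}

By Proposition~\ref{propLip} we only have to consider Lipschitz solutions. By compactness, it is enough to prove the statements in $\Cy_1$ under the normalization of Section~\ref{subsecchar}.

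\subsection{Size of the Singular Set.}
By Proposition~\ref{propsc}, for $|t| < 4$ the function $W = \frac{C_0}{2}|x|^2 - u(\cdot,t)$ is convex in $B_4$. So $\mathfrak{m}_t = \Delta W$ is a nonnegative measure, and $|D^2W| \leq \mathfrak{m}_t$. Testing against a cutoff function gives $\mathfrak{m}_t(B_3) \leq C$.

\begin{lema}\label{lemamass}
For $(x,t) \in \Cy_2$ and $\rho \leq 1/2$,
$$
\omega(x,t;\rho) \leq C\rho^{2-n}\mathfrak{m}_t(B_{2\rho}(x)) + C\rho^2.
$$
\end{lema}

\pf Applying Poincar\'e's inequality twice, we find an affine function $\pi$ such that the mean of $|W - \pi|$ over $B_{2\rho}(x)$ is at most $C\rho^{2-n}\mathfrak{m}_t(B_{2\rho}(x))$. Since $W - \pi$ is convex, the supremum of $|W - \pi|$ over $B_\rho(x)$ is at most $C$ times this mean~\cite[Section 6.3]{EG}.
\qed

\pfof{Theorem~\ref{teopartial}} Let $(x,t) \in \Sigma \cap \Cy_1$. By Proposition~\ref{propeps},
\begin{equation}\label{bad}
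E(x,t;r) \geq \epsilon \quad \mbox{for all} \ r \leq r_0.
\end{equation}
By~\eqref{ETheta} we get $\Theta(x,t) \geq \epsilon$, and then Lemma~\ref{lemamass} gives
$$
\limsup_{\rho \to 0}\rho^{\alpha-n}\mathfrak{m}_t(B_\rho(x)) \geq c > 0.
$$
The standard density theorem~\cite[Theorem 2.56]{AFP} shows that the slice of $\Sigma \cap \Cy_1$ at time $t$ has $\Ha^{n-\alpha}$ measure at most $C\mathfrak{m}_t(B_3) \leq C$.

We turn to the Minkowski dimensions. By Lemma~\ref{lemamass},
$$
N(x,t;r) \leq C + C\sum_{j \geq 0}2^{j(\beta+n-2)}\mathfrak{m}_t(B_{2^{-j}}(x)).
$$
Since $\beta < 2$, integration in $x$ gives
\begin{equation}\label{intN}
\int_{B_2}N(x,t;r)dx \leq C \quad \mbox{for all} \ |t| < 2, \ r \leq r_0.
\end{equation}
Let $(x',t') \in \Sigma \cap \Cy_1$, and let $|x - x'| \leq r$ and $0 \leq t - t' \leq r$. A backward characteristic $\gamma$ from $(x,t)$ satisfies $|\gamma(t') - x'| \leq (A+1)r$. We use~\eqref{bad}, then Lemma~\ref{lemaflat} (i) at $(\gamma(t'),t')$, and then Lemma~\ref{lemaback}, which applies since $r \leq r^\alpha$. This gives
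$$
\epsilon r^{-\kappa} \leq N(x',t';r) \leq CN(\gamma(t'),t';r) \leq CN(x,t;r).
$$
For a $3r$-separated family of points $(x',t')$, the sets $B_r(x') \times [t',t'+r]$ are disjoint. By~\eqref{intN}, such a family in $\Sigma \cap \Cy_1$ has at most $Cr^{\kappa-n-1}$ elements. If it lies in one time slice, it has at most $Cr^{\kappa-n}$ elements. We conclude by letting $\beta \uparrow 2$, that is, $\kappa \uparrow \alpha$.
\qed

\subsection{Solutions without Shocks.}
A characteristic which can be continued forward in time prevents any concentration beyond the critical order.

\begin{lema}\label{lemaforward}
Let $\gamma$ be a characteristic on $[t,t+\tau]$ with graph in $\Cy_3$, and let $x = \gamma(t)$. Then
$$
\omega(x,t;\rho) \leq C_\tau\rho^{2-\alpha} \quad \mbox{for} \ \rho \leq 1, \qquad \mbox{and} \qquad \Theta(x,t) \leq M_0,
$$
where $M_0$ depends only on the data, and $C_\tau$ on the data and $\tau$.
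\end{lema}

\pf We keep $\beta$ fixed, and let $\vartheta \in (0,1)$ be chosen below. Take $r_1 \leq r_0$ so small that $r_1^{1-\alpha} \leq \vartheta$ and $\sum_{j \geq 1}r_j^\alpha \leq \tau$, where $r_j = 2^{1-j}r_1$. Set
$$
t_j = t + \sum_{i \geq j}r_i^\alpha, \qquad e_j = \max_{t \leq s \leq t_j}E(\gamma(s),s;r_j).
$$
Let $s \in [t,t_{j+1}]$ and $|h| \leq r_j$. We apply~\eqref{secondvar} on $[s,s + \vartheta r_j^\alpha] \subset [t,t_j]$, with the affine function $h(\cdot)$ which goes from $h$ to $0$. Its slope is at most $r_j^{1-\alpha}/\vartheta \leq 1$. By Lemma~\ref{lemaflat} (iii),
$$
-\delta_h^2u(\gamma(s),s) \leq Cr_j^{2-\alpha}(\vartheta^{-1} + \vartheta e_j).
$$
By semiconcavity, $\omega(\gamma(s),s;r_j)$ satisfies the same bound. The definition of $E$ gives, at any point,
$$
E(r_{j+1}) \leq 2^{-\kappa}E(r_j) + 4r_j^{\alpha-2}\omega(r_j).
$$
Therefore $e_{j+1} \leq (2^{-\kappa} + C\vartheta)e_j + C/\vartheta$, with $C$ independent of $\vartheta$ and $\tau$. We fix $\vartheta$ so that $2^{-\kappa} + C\vartheta < 1$. Then $\limsup_j e_j \leq C$ and $\sup_je_j \leq e_1 + C$, while $e_1 \leq Cr_1^{\kappa-\beta}$. Finally, $\rho^{\alpha-2}\omega(x,t;\rho) \leq 4e_j$ for $\rho \in [r_{j+1},r_j]$, by~\eqref{ETheta}.
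\qed

\pfof{Theorem~\ref{teogap}} Part (i) follows from~\eqref{ETheta} and Proposition~\ref{propeps}, with $\epsilon_0 = \epsilon$.

For (ii), let $O \subset \Cy_2$ be an open set without shocks. Since $u$ is continuous, differentiable in space and uniformly semiconcave, $Du$ is continuous in $O$. By~\eqref{firstorder}, so is $\partial_tu$, and $u \in C^1(O)$. By Peano's theorem, from each point of $O$ there starts a solution of $\dot\gamma = D_pH(\gamma,s,Du(\gamma,s))$. It stays in $O$ during a time which depends only on $A$ and on the distance to $\partial O$. Along it, $\frac{d}{ds}u(\gamma(s),s) = L + g$, so it is a characteristic. Lemma~\ref{lemaforward} gives $\Theta \leq M_0$ in $O$, and $\omega \leq C\rho^{2-\alpha}$ locally uniformly in $O$. Hence $u$ is $C^{2-\alpha}$ in space, locally uniformly in $O$.
\qed

\begin{remark}\label{rmkuniform}
The proof shows that if there is no shock in $\Cy_2$, then $\omega(x,t;\rho) \leq C\rho^{2-\alpha}$ for $(x,t) \in \Cy_1$ and $\rho \leq 1$, with $C$ depending only on the data.
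\end{remark}


\section{Stability, Large Time Behavior and Singularities without Shocks.}
\label{stabilitysection}

\subsection{Stability and Large Time Behavior.}
Since the excess at a fixed scale involves no derivative of $u$, regularity is stable under uniform convergence.

\begin{prop}\label{propstab}
Assume (A). Let $u_j$ and $u$ be solutions of~\eqref{E}. Assume that they are uniformly bounded, that their gradients are locally uniformly bounded in $Q$, and that $u_j \to u$ locally uniformly in $Q$. Then each regular point of $u$ has a neighborhood where $u_j$ is regular for $j$ large, and where $D^ku_j \to D^ku$ uniformly for every $k$. In particular, a limit in $Q$ of singular points of $u_j$ is a singular point of $u$.
\end{prop}

\pf We normalize around the point as in Section~\ref{subsecchar}. The constants can be taken independent of $j$. By~\eqref{ETheta}, for some $r \leq r_0$ the excess of $u$ at scale $r$ is less than $\epsilon/2$ in a neighborhood of the point. For $j$ large, the excess of $u_j$ is then less than $\epsilon$ there. Proposition~\ref{propeps} gives uniform bounds for all the space derivatives, and the convergence follows by interpolation.
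\qed

\begin{remark}
Let $H = H(x,p)$ satisfy (A) and (B), possibly with a discount term. Suppose that a bounded solution $u(\cdot,t)$ converges locally uniformly in $\Omega$, as $t \to +\infty$, to a stationary solution $u_\infty$. Conditions for this to happen in (CP) are given in~\cite{BT}. Then Proposition~\ref{propstab}, applied to time translates of $u$, shows that the convergence holds in $C^\infty_{loc}$ outside the singular set of $u_\infty$. By Theorem~\ref{teopartial}, this is a closed set of locally finite $\Ha^{n-\alpha}$ measure.
\end{remark}

\subsection{Singularities without Shocks.}
We obtain the example at the threshold between global regularity and blow-up.

\pfof{Theorem~\ref{teocusp}} \textsl{Step 1: elementary bounds.} The solution $u_\lambda$ is the limit, as $\varepsilon \to 0$, of the smooth periodic solutions of the equation with the additional term $-\varepsilon\Delta u$. The maximum principle for these approximations gives
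\begin{equation}\label{basic}
\|u_\lambda - u_{\lambda'}\|_\infty \leq |\lambda - \lambda'|\,\|u_0\|_\infty, \qquad \|Du_\lambda\|_\infty \leq \lambda\|Du_0\|_\infty.
\end{equation}
It also shows that $\max u_\lambda(\cdot,t)$ is nonincreasing and $\min u_\lambda(\cdot,t)$ is nondecreasing. If $\phi$ is periodic with mean $\bar\phi$, then $\I(\phi,x) \leq -c(\phi(x) - \bar\phi)$ at a maximum point and $\I(\phi,x) \geq c(\bar\phi - \phi(x))$ at a minimum point, because $K^\alpha \geq c>0$ on the unit cube. Hence
\begin{equation}\label{decay}
\osc u_\lambda(\cdot,t) \leq \lambda e^{-ct}\osc u_0.
\end{equation}
Next, for a unit vector $e$, the second derivative $w = \partial_{ee}u$ of an approximate solution satisfies
$$
\partial_tw - \I(w) - \varepsilon\Delta w + Du \cdot Dw = -|D\partial_eu|^2.
$$
So $y(t) = \|D^2u(\cdot,t)\|_\infty$ satisfies $y(t) \leq y(0) + \int_0^ty^2$. Thus, for each $\Lambda > 0$ there is $t_1 > 0$ such that
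\begin{equation}\label{short}
\|D^2u_\lambda(\cdot,t)\|_\infty \leq 2\Lambda\|D^2u_0\|_\infty \quad \mbox{for} \ \lambda \leq \Lambda, \ t \leq t_1.
\end{equation}
By Theorem~\ref{teogap} (i), these solutions have no singular point with $t \leq t_1$.

\textsl{Step 2: the set $J$ of those $\lambda$ for which $u_\lambda$ has a singular point is closed.} Let $\lambda_j \in J$, $\lambda_j \to \lambda$, and let $(x_j,t_j)$ be a singular point of $u_{\lambda_j}$. By periodicity we may assume that $x_j \to x$. By Step 1, $t_j$ is bounded away from zero. If $t_j \to +\infty$ along a subsequence, then by~\eqref{decay} the solutions $u_{\lambda_j}(y,t_j + s) - u_{\lambda_j}(0,t_j)$ converge to zero uniformly for $|s| \leq 1$. Proposition~\ref{propstab} would then make $(x,0)$ a singular point of the zero solution, which is absurd. So $t_j \to t \in (0,+\infty)$ along a subsequence. By~\eqref{basic} and Proposition~\ref{propstab}, $(x,t)$ is a singular point of $u_\lambda$.

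The same argument shows that, for each $\lambda$, the singular times of $u_\lambda$ lie in a compact subset of $(0,+\infty)$.

\textsl{Step 3: $J$ is not empty.} Suppose that $\lambda \geq 1$ and that $u_\lambda$ has no shock. As in the proof of Theorem~\ref{teogap}, a characteristic starts from each point of $Q$, and now it is defined for all later times. Here $L = |v|^2/2$, and $\|g\|_\infty \leq C\lambda$ by~\eqref{basic}. We compare this characteristic with the curves $\gamma \pm h(\cdot)$, where $h(\cdot)$ goes linearly from $h$ to $0$ in time $\tau$. As in~\eqref{secondvar}, but now with no restriction on $\dot h$,
$$
-\delta_h^2u_\lambda(x,t) \leq |h|^2/\tau + C\lambda\tau.
$$
Taking $\tau = \lambda^{-1/2}$ and letting $t \to 0$, we obtain $-\delta_h^2u_0(x) \leq (|h|^2 + C)\lambda^{-1/2}$ for all $x$ and $h$. Since $u_0$ is periodic and nonconstant, it is not convex. So this inequality fails for $\lambda$ large, and then $u_\lambda$ has a shock.

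\textsl{Step 4: conclusion.} Let $\lambda^* = \min J$. It is positive, because $0 \notin J$. Statement (i) holds by definition. For $\lambda < \lambda^*$ the solution $u_\lambda$ has no shock. Take $t_1$ as in~\eqref{short} with $\Lambda = \lambda^*$. By~\eqref{basic}, the same normalization and the same data can be used around every point with $t \geq t_1$ and for every $\lambda < \lambda^*$. Remark~\ref{rmkuniform} for $t \geq t_1$, \eqref{short} for $t \leq t_1$, and the boundedness of $u_\lambda$ for large $|h|$ give
$$
|\delta_h^2u_\lambda(x,t)| \leq C|h|^{2-\alpha} \quad \mbox{for all} \ (x,t) \in Q, \ h \in \R^n, \ \lambda < \lambda^*.
$$
By~\eqref{basic}, this bound passes to the limit $\lambda \uparrow \lambda^*$. Hence $Du_{\lambda^*}(\cdot,t)$ is uniformly bounded in $C^{1-\alpha}$. In particular $u_{\lambda^*}$ has no shock, so it is $C^1$. This proves (ii). Finally, $\lambda^* \in J$, and the singular times are confined by Step 2. At a singular point, $\Theta$ is finite by the last bound and positive by Theorem~\ref{teogap} (i). This proves (iii).
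\qed


\begin{thebibliography}{99}

\bibitem{ADV} N. Alibaud, J. Droniou and J. Vovelle, \emph{Occurrence and non-appearance of shocks in fractal Burgers equations.} J. Hyperbolic Differ. Equ. 4 (2007).

\bibitem{AFP} L. Ambrosio, N. Fusco and D. Pallara, \emph{Functions of Bounded Variation and Free Discontinuity Problems.} Oxford University Press, 2000.

\bibitem{ASS} S. Armstrong, L. Silvestre and C. Smart, \emph{Partial regularity of solutions of fully nonlinear, uniformly elliptic equations.} Comm. Pure Appl. Math. 65 (2012).

\bibitem{BCD} M. Bardi and I. Capuzzo-Dolcetta, \emph{Optimal Control and Viscosity Solutions of Hamilton-Jacobi-Bellman Equations.} Birkh\"auser, 1997.

\bibitem{Barles} G. Barles, \emph{A weak Bernstein method for fully nonlinear elliptic equations.} Differential Integral Equations 4 (1991).

\bibitem{BCCI} G. Barles, E. Chasseigne, A. Ciomaga and C. Imbert, \emph{Lipschitz regularity of solutions for mixed integro-differential equations.} J. Differential Equations 252 (2012).

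\bibitem{BI} G. Barles and C. Imbert, \emph{Second-order elliptic integro-differential equations: viscosity solutions' theory revisited.} Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 25 (2008).

\bibitem{BKLT} G. Barles, S. Koike, O. Ley and E. Topp, \emph{Regularity results and large time behavior for integro-differential equations with coercive Hamiltonians.} Calc. Var. Partial Differential Equations 54 (2015).

\bibitem{BLT} G. Barles, O. Ley and E. Topp, \emph{Lipschitz regularity for integro-differential equations with coercive Hamiltonians and application to large time behavior.} Nonlinearity 30 (2017).

\bibitem{BT} G. Barles and E. Topp, \emph{Existence, uniqueness, and asymptotic behavior for nonlocal parabolic problems with dominating gradient terms.} SIAM J. Math. Anal. 48 (2016).

\bibitem{CKN} L. Caffarelli, R. Kohn and L. Nirenberg, \emph{Partial regularity of suitable weak solutions of the Navier-Stokes equations.} Comm. Pure Appl. Math. 35 (1982).

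\bibitem{CMS} P. Cannarsa, A. Mennucci and C. Sinestrari, \emph{Regularity results for solutions of a class of Hamilton-Jacobi equations.} Arch. Rational Mech. Anal. 140 (1997).

\bibitem{CS} P. Cannarsa and C. Sinestrari, \emph{Semiconcave Functions, Hamilton-Jacobi Equations, and Optimal Control.} Birkh\"auser, 2004.

\bibitem{CCS} C. H. Chan, M. Czubak and L. Silvestre, \emph{Eventual regularization of the slightly supercritical fractional Burgers equation.} Discrete Contin. Dyn. Syst. 27 (2010).

\bibitem{CdRMP} P.-\'E. Chaudru de Raynal, S. Menozzi and E. Priola, \emph{Schauder estimates for drifted fractional operators in the supercritical case.} J. Funct. Anal. 278 (2020).

\bibitem{CMP} K. Chickering, R. Moreno-Vasquez and G. Pandya, \emph{Asymptotically self-similar shock formation for 1D fractal Burgers' equation.} SIAM J. Math. Anal. 55 (2023).

\bibitem{CLLT} A. Ciomaga, T. M. L\^e, O. Ley and E. Topp, \emph{Improved regularity for nonlocal Hamilton-Jacobi equations with superlinear Hamiltonians.} arXiv:2609.16918 (2026).

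\bibitem{CG} M. Cirant and A. Goffi, \emph{On the existence and uniqueness of solutions to time-dependent fractional MFG.} SIAM J. Math. Anal. 51 (2019).

\bibitem{CH} M. Colombo and S. Haffter, \emph{Estimate on the dimension of the singular set of the supercritical surface quasigeostrophic equation.} Ann. PDE 7 (2021).

\bibitem{CW} P. Constantin and J. Wu, \emph{Regularity of H\"older continuous solutions of the supercritical quasi-geostrophic equation.} Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 25 (2008).

\bibitem{DDL} H. Dong, D. Du and D. Li, \emph{Finite time singularities and global well-posedness for fractal Burgers equations.} Indiana Univ. Math. J. 58 (2009).

\bibitem{DI} J. Droniou and C. Imbert, \emph{Fractal first-order partial differential equations.} Arch. Ration. Mech. Anal. 182 (2006).

\bibitem{EG} L. C. Evans and R. F. Gariepy, \emph{Measure Theory and Fine Properties of Functions.} CRC Press, 1992.

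\bibitem{Fathi} A. Fathi, \emph{Regularity of $C^1$ solutions of the Hamilton-Jacobi equation.} Ann. Fac. Sci. Toulouse Math. 12 (2003).

\bibitem{Imbert} C. Imbert, \emph{A non-local regularization of first order Hamilton-Jacobi equations.} J. Differential Equations 211 (2005).

\bibitem{Kiselev} A. Kiselev, \emph{Nonlocal maximum principles for active scalars.} Adv. Math. 227 (2011).

\bibitem{KNS} A. Kiselev, F. Nazarov and R. Shterenberg, \emph{Blow up and regularity for fractal Burgers equation.} Dyn. Partial Differ. Equ. 5 (2008).

\bibitem{OP} S.-J. Oh and F. Pasqualotto, \emph{Gradient blow-up for dispersive and dissipative perturbations of the Burgers equation.} Arch. Ration. Mech. Anal. 248 (2024).

\bibitem{Savin} O. Savin, \emph{Small perturbation solutions for elliptic equations.} Comm. Partial Differential Equations 32 (2007).

\bibitem{Serra} J. Serra, \emph{Regularity for fully nonlinear nonlocal parabolic equations with rough kernels.} Calc. Var. Partial Differential Equations 54 (2015).

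\bibitem{Silvestre1} L. Silvestre, \emph{On the differentiability of the solution to the Hamilton-Jacobi equation with critical fractional diffusion.} Adv. Math. 226 (2011).

\bibitem{Silvestre2} L. Silvestre, \emph{On the differentiability of the solution to an equation with drift and fractional diffusion.} Indiana Univ. Math. J. 61 (2012).

\end{thebibliography}

\end{document}
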